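\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathsf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\uu}{\check{\mathfrak u}}
\newcommand{\F}{\mathcal F}
\newcommand{\bord}{\partial\Gamma}
\newcommand{\Hff}{\mathrm{Hff}}
\newcommand{\PGL}{\mathsf{PGL}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}

\numberwithin{equation}{section}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{corN}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\title[One-dimensional limit sets]{One-dimensional limit sets of Anosov representations and applications}
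\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Bowen's theorem on quasi-circles to all Zariski-dense Anosov representations. If the group is not virtually free, then its limit set in a minimal flag manifold either is a Lipschitz circle or has Hausdorff dimension strictly greater than one. The first case forces the corresponding root to have multiplicity one. We deduce that, among Zariski-dense Anosov representations, the higher-rank Teichm\"uller spaces are characterized by having limit curves of dimension one. We also deduce that an irreducible projective Anosov surface group in $\PGL(d,\C)$ with a limit curve of dimension one is real.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a word-hyperbolic group and let $\G$ be the group of real points of a Zariski-connected semi-simple real-algebraic group. Denote by $\Delta$ a set of simple restricted roots, by $\g_\sigma$ the root space of $\sigma\in\Delta$, and by $\mu$ the Cartan projection. For $\theta\subset\Delta$, a $\theta$-Anosov representation $\rho:\Gamma\to\G$ comes with an equivariant embedding
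$$\xi^\theta:\bord\to\F_\theta$$
into a flag manifold of $\G$, whose image is the \emph{limit set}. We write $\Hff_\theta(\rho)$ for its Hausdorff dimension with respect to a Riemannian metric. For $\sigma\in\theta$ the \emph{entropy} of $\sigma$ is
$$h^\sigma_\rho=\inf\Big\{t>0:\sum_{\gamma\in\Gamma}e^{-t\sigma(\mu(\rho\gamma))}<\infty\Big\}.$$

If $\Gamma$ is not virtually free then $\bord$ contains a circle (Bonk-Kleiner \cite{BK}), and one has
\begin{equation}\label{basic}1\leq\Hff_\sigma(\rho)\leq h^\sigma_\rho,\end{equation}
the second inequality being due to Glorieux-Monclair-Tholozan \cite{GMT} and Pozzetti-Sambarino-Wienhard \cite{PSW1}. The purpose of this paper is to understand the representations that attain the value $1$. Throughout, $S$ is a closed oriented surface of genus at least $2$.

\subsection{Limit sets of dimension one}

A \emph{Lipschitz curve} is a subset that is locally, in smooth charts, the graph of a Lipschitz map defined on an interval. The following is proved in \S\,\ref{proofA}.

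\begin{thmA}\label{A}
Assume $\Gamma$ is not virtually free, and let $\rho:\Gamma\to\G$ be $\{\sigma\}$-Anosov with Zariski-dense image. The following are equivalent:
\begin{enumerate}
\item[(i)] $\Hff_\sigma(\rho)=1$;
\item[(ii)] $h^\sigma_\rho=1$;
\item[(iii)] $\bord$ is a circle and $\xi^\sigma(\bord)$ is a Lipschitz curve.
\end{enumerate}
If they hold, then $\dim\g_\sigma=1$.
\end{thmA}

The root of $\mathsf{PSL}(2,\C)$ has multiplicity $2$, so for quasi-Fuchsian groups this is Bowen's theorem \cite{Bowen}. Extensions of that theorem in rank one were obtained by Bishop-Jones \cite{BJ}, Yue \cite{Yue} and Kapovich \cite{Kap}, among others.

In higher rank the action on $\F_\sigma$ is not conformal, and the second inequality in \eqref{basic} can be strict. Pozzetti-Sambarino-Wienhard showed that it is an equality for hyperconvex representations \cite{PSW1}, and they computed the entropy when the limit set is Lipschitz \cite{PSW2}, which is the implication (iii)$\Rightarrow$(ii). For hyperconvex surface groups, the multiplicity statement is due to Pozzetti-Sambarino \cite{PoS}. For $\mathsf{SL}(3,\R)$, Li-Pan-Xu \cite{LPX} computed the Hausdorff dimension by means of stationary measures, and found that it jumps when one deforms the reducible representations studied by Barbot \cite{Barbot}.

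The main point of Theorem \ref{A} is the implication (i)$\Rightarrow$(iii), for which we need neither hyperconvexity nor a dimension formula. We restrict affine functions to the limit set. If one of them is monotone on an open arc, then Zariski-density produces a system of monotone coordinates, and the limit set is Lipschitz. Otherwise the limit set folds over itself at every scale, uniformly by compactness, and many level sets have positive dimension. Obtaining dimension from level sets is an old idea that goes back to Marstrand \cite{Mar}. It is useful here because the target of a real function is one-dimensional, so that the lack of conformality plays no role. For the same reason, the argument does not address limit spheres of higher dimension.

\subsection{Higher-rank Teichm\"uller spaces}

Guichard-Wienhard \cite{GW2} single out the pairs $(\G,\Theta)$ that admit a \emph{$\Theta$-positive structure}. The associated $\Theta$-positive representations of $\pi_1S$ include Hitchin representations into split groups and maximal representations into Hermitian groups of tube type. They are $\Theta$-Anosov and form connected components of the character variety (Guichard-Labourie-Wienhard \cite{GLW}, Beyrer-Guichard-Labourie-Pozzetti-Wienhard \cite{BGLPW}). In \S\,\ref{positive} we show that Hausdorff dimension detects them.

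\begin{thmA}[Positivity is minimality of dimension]\label{B}
Assume $\g$ is simple and $\G$ has a $\Theta$-positive structure. Let $\rho:\pi_1S\to\G$ be $\Theta$-Anosov with Zariski-dense image. The following are equivalent:
\begin{enumerate}
\item[(i)] $\rho$ is $\Theta$-positive;
\item[(ii)] $\Hff_\Theta(\rho)=1$;
\item[(iii)] $h^\sigma_\rho=1$ for every $\sigma\in\Theta$.
\end{enumerate}
\end{thmA}

Rectifiability and entropy one for positive representations were established, in varying generality, by Labourie \cite{Lab}, Burger-Iozzi-Labourie-Wienhard \cite{BILW}, Potrie-Sambarino \cite{PS} and Pozzetti-Sambarino-Wienhard \cite{PSW1,PSW2}. Theorem \ref{B} provides the converse. For the full flag manifold no assumption on $\G$ is needed:

\begin{corN}[Corollary \ref{borel}]
Let $\g$ be simple and let $\rho:\pi_1S\to\G$ be $\Delta$-Anosov with Zariski-dense image. Then $\Hff_\Delta(\rho)=1$ if and only if $\g$ is split and $\rho$ is Hitchin.
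\end{corN}

Zariski-density cannot be dropped: the sum of a Fuchsian representation in $\mathsf{SL}(2,\R)$ and a trivial line is $\Delta$-Anosov in $\mathsf{SL}(3,\R)$ and has a smooth limit curve.

\subsection{Higher quasi-circles}

Our starting point was the following result of Sambarino \cite{S}. Near a Zariski-dense Hitchin representation, the only characters in the complexified group that satisfy $\Hff_\sigma=1$ are the real ones. His proof identifies the Hessian of $\Hff_\sigma$ with a pressure form, following Bridgeman-Pozzetti-Sambarino-Wienhard \cite{BPSW}, and shows that this form is definite. A global statement was proved by Farre-Pozzetti-Viaggi \cite{FPV} for hyperconvex representations and the full flag manifold of $\C^d$. We obtain global statements for one root at a time, with no hyperconvexity.

\begin{corN}[Corollary \ref{bowen} - Bowen's theorem in $\PGL(d,\C)$]
Let $\rho:\pi_1S\to\PGL(d,\C)$ be irreducible and projective Anosov. If its limit curve in $\PP(\C^d)$ has Hausdorff dimension $1$, then $\rho$ is conjugate into $\PGL(d,\R)$.
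\end{corN}

\begin{corN}[Corollary \ref{grass}]
Let $\rho:\pi_1S\to\PGL(d,\C)$ be $\{\sigma_k\}$-Anosov and Zariski-dense over $\C$. If its limit curve in $\mathrm{Gr}_k(\C^d)$ has Hausdorff dimension $1$, then either $\rho$ is conjugate into $\PGL(d,\R)$, or $d=2k$ and $\rho$ is conjugate to a maximal representation in $\mathsf{PU}(k,k)$.
\end{corN}

At Fuchsian points the Hessian of $\Hff_{\sigma_k}$ can degenerate. It is shown in \cite{S} that this happens in the direction of an exponent $e$ exactly when $(d,e,k)$ solves a certain Diophantine equation. The solutions include all triples with $d=2k$ and $e$ even, several other infinite families, and sporadic triples such as $(17,4,3)$ and $(58,8,3)$; a complete list is not known. The last corollary shows that, for Zariski-dense representations, rigidity does not depend on this list: it holds whenever $d\neq2k$.

\section{Preliminaries}

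The group $\Gamma$ is non-elementary throughout. An \emph{arc} is a subset homeomorphic to $[0,1]$, and an \emph{open arc} is one homeomorphic to $(0,1)$.

\subsection{Notations from Lie theory}\label{lie}

Fix a maximal compact subgroup $\mathsf K$, a compatible Cartan subspace $\mathfrak a$ and a Weyl chamber, so that $g\in\mathsf K\exp(\mu(g))\mathsf K$ for all $g\in\G$. A non-empty $\theta\subset\Delta$ determines opposite parabolic subgroups $\mathsf P_\theta$ and $\check{\mathsf P}_\theta$, and flag manifolds $\F_\theta=\G/\mathsf P_\theta$ and $\check\F_\theta=\G/\check{\mathsf P}_\theta$ with base points $o$ and $\check o$. We regard $\F_\theta$ as a submanifold of a Euclidean space. The natural map $\F_\theta\to\prod_{\sigma\in\theta}\F_\sigma$ is a smooth embedding.

The nilradical $\uu$ of the Lie algebra of $\check{\mathsf P}_\theta$ is the sum of the $\g_{-\alpha}$, where $\alpha$ ranges over the positive roots involving some element of $\theta$. The map $Y\mapsto\exp(Y)o$ is an algebraic isomorphism from $\uu$ onto the set of flags transverse to $\check o$, and it identifies $\uu$ with $\mathsf T_o\F_\theta$. For $\sigma\in\theta$ we denote by $Y_\sigma$ the component of $Y$ in $\g_{-\sigma}$. Since $\sigma$ is simple, $\exp(Y)\mapsto Y_\sigma$ is a group morphism.

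For $\sigma\in\Delta$, Tits \cite{Tits} provides an irreducible representation $V$ of $\G$ and equivariant embeddings $\F_\sigma\subset\PP(V)$ and $\check\F_\sigma\subset\PP(V^*)$, under which $[v]$ and $[\beta]$ are transverse if and only if $\beta(v)\neq0$.

\subsection{The boundary of $\Gamma$}

Fix a word length $|\cdot|$, its Gromov product $(\cdot|\cdot)$ based at the identity, and a visual metric $d$ on $\bord$ of diameter at most $1$. Balls $B(x,r)$ are closed. The action on $\bord$ is minimal, and the pairs $(g^+,g^-)$ of fixed points of infinite-order elements are dense in $\bord\times\bord$.

There is $C_0\geq1$ with the following property. For all $x\in\bord$ and $0<r\leq1$ there is $\gamma\in\Gamma$, with $|\gamma|\leq C_0(1+|\log r|)$, such that for all $a\neq b$ in $\bord$
\begin{equation}\label{zoom}
\frac1{C_0}\leq\frac{d(\gamma a,\gamma b)\,\max\{r,d(x,a)\}\,\max\{r,d(x,b)\}}{r\,d(a,b)}\leq C_0.
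\end{equation}
This is the change of base point formula for visual metrics: one takes $\gamma^{-1}$ on a geodesic ray towards $x$, at the depth corresponding to $r$.

\subsection{Anosov representations}

This notion is due to Labourie \cite{Lab} and Guichard-Wienhard \cite{GW1}. We use the characterization of Kapovich-Leeb-Porti \cite{KLP} and Bochi-Potrie-Sambarino \cite{BPS}: $\rho$ is \emph{$\theta$-Anosov} if there is $c>0$ such that
$$\sigma(\mu(\rho\gamma))\geq c|\gamma|-1/c\qquad\textrm{for all }\gamma\in\Gamma\textrm{ and }\sigma\in\theta.$$
In this case (see also \cite{GGKW}) there are injective, equivariant, H\"older-continuous maps $\xi=\xi^\theta:\bord\to\F_\theta$ and $\check\xi:\bord\to\check\F_\theta$ with the following properties.
\begin{itemize}
\item[-] If $x\neq z$ then $\xi(x)$ is transverse to $\check\xi(z)$.
\item[-] If $\gamma_n\to x$, $\gamma_n^{-1}\to z$ and $\rho(\gamma_n)=k_n\exp(\mu(\rho\gamma_n))l_n$ with $k_n,l_n\in\mathsf K$, then
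\begin{equation}\label{cartan}k_no\to\xi(x)\quad\textrm{and}\quad l_n^{-1}\check o\to\check\xi(z).\end{equation}
\end{itemize}

The inverse of $\xi$ is also H\"older-continuous. Indeed, \eqref{zoom} with $r=d(x,y)$ gives an element $\gamma$ such that $\gamma x$ and $\gamma y$, and hence their images under $\xi$, are a definite distance apart; and $\rho(\gamma)$ is $e^{C|\gamma|}$-Lipschitz on $\F_\theta$ for a uniform $C$.

\subsection{Zariski-dense sub-semigroups}

From here until the end of \S\,\ref{positive}, $\rho$ is $\theta$-Anosov with Zariski-dense image. For $O\subset\bord$ let
$$\Gamma_O=\{\gamma\in\Gamma:\gamma O\subset O\}.$$

\begin{lemma}\label{dense}
Let $O\subset\bord$ be open, non-empty and not dense. Then $\rho(\Gamma_O)$ is Zariski-dense in $\G$, and so is the image of the kernel of any morphism $\Gamma_O\to\{\pm1\}$. In particular $\xi(O)$ is Zariski-dense in $\F_\theta$.
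\end{lemma}

\begin{proof}
The Zariski closure $\mathsf H$ of the semigroup $\rho(\Gamma_O)$ is a group. Choose $g\in\Gamma$ with $g^+\in O$ and $g^-\notin\overline O$. All large powers of $g$ lie in $\Gamma_O$, so $\rho(g)\in\mathsf H$. If $\gamma g^+\neq g^-$, then $g^n\gamma g^n\in\Gamma_O$ for large $n$, so $\rho(\gamma)\in\mathsf H$. For arbitrary $\gamma$, apply this to $\gamma'$ and $\gamma\gamma'$, where $\gamma'g^+\notin\{g^-,\gamma^{-1}g^-\}$. Thus $\mathsf H=\G$.

Two translates of the kernel of a morphism to $\{\pm1\}$ cover $\Gamma_O$, and $\G$ is Zariski-irreducible. This gives the second claim. Finally, $\xi(O)$ contains an orbit of $\rho(\Gamma_O)$.
\end{proof}

\begin{lemma}\label{chart}
Assume $\theta=\{\sigma\}$. Let $O$ be as in Lemma \ref{dense}, and let $f$ be a non-constant rational function on $\F_\sigma$ that is regular along $\xi(O)$. For every $x\in O$ there are $\gamma_1,\dots,\gamma_N\in\Gamma_O$ such that the functions $f\circ\rho(\gamma_i)$ form a chart of $\F_\sigma$ at $\xi(x)$.
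\end{lemma}

\begin{proof}
Put $p=\xi(x)$. The left-invariant vector fields on $\G$ that annihilate $g\mapsto f(gp)$ form a Lie subalgebra. It is proper, since $f$ is not constant, and it contains the Lie algebra of the stabilizer of $p$. The latter is a maximal parabolic subalgebra, so the two coincide. Hence for every non-zero $v\in\mathsf T_p\F_\sigma$ the rational function $g\mapsto \mathrm d_p(f\circ g)(v)$ is not identically zero. By Lemma \ref{dense} it does not vanish identically on $\rho(\Gamma_O)$. The differentials $\mathrm d_p(f\circ\rho(\gamma))$, for $\gamma\in\Gamma_O$, therefore span the cotangent space.
\end{proof}

\section{Folds and Hausdorff dimension}

In this section $\theta=\{\sigma\}$. For $z\in\bord$ choose $\beta_z\in V^*$ representing $\check\xi(z)$, and consider the space of \emph{affine functions}
$$\mathcal A_z=\{\alpha/\beta_z:\alpha\in V^*\}$$
on $\F_\sigma$. These are regular along $\xi(\bord\setminus\{z\})$, and $\rho(\gamma)$ carries $\mathcal A_z$ to $\mathcal A_{\gamma z}$. Since $V$ is irreducible, $\alpha/\beta_z$ is constant only if $\alpha\in\R\beta_z$.

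\begin{defi}
We say $\rho$ is \emph{folded} if the following holds for every $z\in\bord$ and every non-constant $f\in\mathcal A_z$: each non-empty open subset of $\bord\setminus\{z\}$ contains two disjoint arcs whose images under $f\circ\xi$ share an interval of positive length.
\end{defi}

\subsection{Monotone functions}

\begin{lemma}\label{monotone}
Assume $\bord$ is a circle. If there is a non-constant rational function $f$ on $\F_\sigma$ such that $f\circ\xi$ is defined and monotone on an open arc, then $\xi(\bord)$ is a Lipschitz curve.
\end{lemma}

\begin{proof}
Shrink the open arc to a non-dense one $O$, pick $x\in O$, and consider the chart $f_i=f\circ\rho(\gamma_i)$ of Lemma \ref{chart}. Each $f_i\circ\xi=f\circ\xi\circ\gamma_i$ is monotone on $O$. After changing signs we may assume that all of them are non-decreasing. Near $x$ their sum is then strictly increasing, because $\xi$ is injective, and each $f_i\circ\xi$ is a $1$-Lipschitz function of this sum. So the limit set is a Lipschitz graph near $\xi(x)$. By minimality, the same holds near every point.
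\end{proof}

\begin{prop}\label{dichotomy}
Assume $\Gamma$ is not virtually free. If $\rho$ is not folded, then $\bord$ is a circle and $\xi(\bord)$ is a Lipschitz curve.
\end{prop}

\begin{proof}
Let $z$, $f$ and an open set $O$ contradict the definition. We may shrink $O$ so that $z\notin\overline O$. Put $\varphi=f\circ\xi$. By \cite{BK} there is a circle $\mathcal S\subset\bord$.

Suppose $\mathcal S\neq\bord$. Applying a large power of an element $g$ with $g^+\in O$ and $g^-\notin\mathcal S$, we may assume that $\mathcal S\subset O$. Lemma \ref{chart}, at a point of $\mathcal S$, gives $\gamma\in\Gamma_O$ such that $\varphi$ is not constant on the circle $\gamma\mathcal S\subset O$. The two arcs of this circle that join a maximum of $\varphi$ to a minimum have the same image. Shortening them slightly makes them disjoint, which contradicts the choice of $O$.

Hence $\bord$ is a circle, and we may assume that $O$ is an open arc. If $\varphi$ were not monotone on $O$, there would be $x_1<x_2<x_3$ in $O$ with $\varphi(x_2)$ strictly larger, or strictly smaller, than both $\varphi(x_1)$ and $\varphi(x_3)$. Slightly shortening $[x_1,x_2]$ and $[x_2,x_3]$ would give the same contradiction. So Lemma \ref{monotone} applies.
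\end{proof}

\subsection{Folds are uniform}

Given $f\in\mathcal A_z$ and a ball $B(x,r)$ not containing $z$, denote by $\osc(x,r)$ the diameter of $f\circ\xi(B(x,r))$.

\begin{lemma}\label{uniform}
If $\rho$ is folded, there are $\kappa,\eta\in(0,1)$ such that the following holds for all $z\in\bord$, all non-constant $f\in\mathcal A_z$, and all $x,r$ with $0<4r\leq d(x,z)$.
\begin{enumerate}
\item[(i)] For all $y\in B(x,r)$ and all integers $q\geq1$, $\osc(y,4^{-q}r)\geq\kappa^q\osc(x,r)>0$.
\item[(ii)] The ball $B(x,r/2)$ contains two arcs, at distance at least $\eta r$ from each other, whose images under $f\circ\xi$ share an interval of length $\eta\osc(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma$ be given by \eqref{zoom} and put $c=1/(8C_0)$. That inequality yields:
\begin{itemize}
\item[-] $\gamma B(x,r)$ lies at distance at least $2c$ from $\gamma z$;
\item[-] $\gamma B(y,r/4)\supset B(\gamma y,c)$ for every $y\in B(x,r)$;
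\item[-] $d(a,b)\geq r\,d(\gamma a,\gamma b)/C_0$ for $a,b\in B(x,r)$.
\end{itemize}
The statements to be proved are unchanged if $f$ is composed with an affine automorphism of $\R$. We may thus assume that $f\circ\rho(\gamma)^{-1}\in\mathcal A_{\gamma z}$ is \emph{normalized}, meaning that it equals $\alpha/\beta$ with $(\alpha,\beta)$ orthonormal for a fixed inner product on $V^*$.

The triples $(z',f',y')$ with $f'\in\mathcal A_{z'}$ normalized and $d(y',z')\geq2c$ form a compact set. On this set $f'(\xi(y'))$ is continuous, hence bounded. So $\osc(x,r)$ is bounded above by a uniform constant.

For each such triple, $B(y',c/2)$ contains two disjoint arcs whose images under $f'\circ\xi$ overlap. For all nearby triples $(z'',f'',y'')$ the same two arcs lie in $B(y'',c)$, and at least half of the overlap persists. By compactness, every ball $B(y',c)$ contains two arcs whose distance and whose overlap are bounded below by a uniform constant.

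Pulling back by $\gamma$, with $y'=\gamma x$, gives (ii). The overlap also bounds the oscillation from below, so taking $y'=\gamma y$ gives (i) for $q=1$. The general case of (i) follows by iterating with center $y$.
\end{proof}

\subsection{Folds increase dimension}

\begin{prop}\label{dimension}
If $\rho$ is folded then $\Hff_\sigma(\rho)>1$.
\end{prop}

\begin{proof}
Fix $z$ and a non-constant $f\in\mathcal A_z$, and put $\varphi=f\circ\xi$. Fix a ball $B(x_0,r_0)$ with $0<8r_0\leq d(x_0,z)$. Choose integers $p$ and $m$ with
$$4^{-p}\leq\eta/8\qquad\textrm{and}\qquad m\geq\max\big\{2\kappa^{-p-1},\,4/(\eta\kappa)\big\}.$$
We will repeatedly use that, if $I$ is an arc and $J'\subset\varphi(I)$ is a compact interval of positive length, then some sub-arc of $I$ has image exactly $J'$. In particular, by Lemma \ref{uniform}(ii), there is an arc $I_0\subset B(x_0,r_0/2)$ with
$$0<|\varphi(I_0)|\leq\kappa^p\osc(x_0,r_0).$$

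\smallskip\noindent\emph{Step 1: the children of an arc.}
Let $I\subset B(x_0,r_0)$ be an arc whose image $J=\varphi(I)$ satisfies $0<|J|\leq|\varphi(I_0)|$. Choose $x_I\in I$ that is mapped to the midpoint of $J$. Let $r_I$ be the largest number of the form $4^{-j}r_0$, with $j\geq0$, such that $\osc(x_I,r_I)\leq|J|/2$. By Lemma \ref{uniform}(i) one has $r_I<4^{-p}r_0$. Maximality, and the same lemma, then give
\begin{equation}\label{scale}
\osc(x_I,4r_I)>|J|/2\qquad\textrm{and}\qquad\osc(x_I,r_I)\geq\kappa|J|/2.
\end{equation}

Divide $J$ into $m$ intervals of equal length. By Lemma \ref{uniform}(ii), the ball $B(x_I,r_I/2)$ contains two arcs, at least $\eta r_I$ apart, whose images share an interval of length at least $\eta\kappa|J|/2\geq2|J|/m$. This interval lies in $J$, so it contains one of the $m$ pieces. We choose such a piece and call it the \emph{fold} of $I$.

In each of the two arcs choose a sub-arc whose image is the fold; these are the \emph{twin children} of $I$. For each of the other $m-1$ pieces choose one sub-arc of $I$ having that piece as its image; these are the other children of $I$. Every child lies in the $r_I$-neighborhood of $I$.

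\smallskip\noindent\emph{Step 2: descendants do not wander.}
Suppose that $4r\leq d(x,z)$, and that an arc $I$ as in Step 1 satisfies
\begin{equation}\label{hyp}I\subset B(x,r/2)\qquad\textrm{and}\qquad|\varphi(I)|\leq\kappa^p\osc(x,r).\end{equation}
We claim that all descendants of $I$ lie in the $\eta r/4$-neighborhood of $I$.

Indeed, let $I'$ be a descendant of generation $i\geq0$, which by induction lies in $B(x,r)$. As $1/m\leq\kappa^p$, we have $|\varphi(I')|\leq\kappa^{p(i+1)}\osc(x,r)$. Lemma \ref{uniform}(i) then forces $r_{I'}<4^{-p(i+1)}r$. The sum of these bounds over $i\geq0$ is at most $\eta r/4$, which proves the claim.

Applied to $I_0$ and $B(x_0,r_0)$, this induction shows that the construction can be continued indefinitely inside $B(x_0,r_0)$. By \eqref{scale} and the choice of $m$, condition \eqref{hyp} also holds for each twin child of an arc $I$, with the ball $B(x_I,r_I)$. Hence the descendants of the two twins stay in this ball, and those of one twin stay at least $\eta r_I/2$ away from those of the other.

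Now $\varphi$ is H\"older-continuous on $B(x_0,2r_0)$, so \eqref{scale} bounds $r_I$ from below by a constant times a power of $|\varphi(I)|$. Since $\xi^{-1}$ is also H\"older-continuous, there are $b,c>0$ such that:
\begin{itemize}
\item[$(*)$] if two arcs of generation at most $k$ are twins, then the images under $\xi$ of the descendants of one are at distance at least $c\,m^{-bk}$ from those of the other.
\end{itemize}

\smallskip\noindent\emph{Step 3: a measure on the limit set.}
Consider a sequence of digits $d_k$, uniform in $\{1,\dots,m\}$, and a sequence of fair coins, all independent. Given $I_{k-1}$, let $I_k$ be a child whose image is the $d_k$-th piece of $\varphi(I_{k-1})$. If that piece is the fold, the $k$-th coin decides between the twins.

Let $N_k$ be the number of folds met during the first $k$ steps. Whatever the past, each step meets the fold with probability $1/m$. By the law of large numbers there is $k_0$ such that the event
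$$\mathcal E=\{N_k\geq k/(2m)\textrm{ for all }k\geq k_0\}$$
has positive probability. On $\mathcal E$ infinitely many folds are met, and $r_{I_k}\to0$. So by Step 2 the arcs $I_k$ converge to a point $x_\infty$. The value $\varphi(x_\infty)$ is the point $t\in\varphi(I_0)$ with expansion $(d_k)$. It depends only on the digits, and it is uniformly distributed. Define a non-zero measure on the limit set by
$$\nu(B)=\mathrm{Prob}\big(\mathcal E\cap\{\xi(x_\infty)\in B\}\big).$$

Let $B\subset\F_\sigma$ be a ball of small radius $\varrho$, and let $k\geq k_0$ be the largest integer with $c\,m^{-bk}>2\varrho$. Fix the digits. By $(*)$, all outcomes in $\mathcal E$ with $\xi(x_\infty)\in B$ have the same arcs $I_1,\dots,I_k$. So their conditional probability is at most $2^{-N_k}\leq2^{-k/(2m)}$.

Moreover $f$ is Lipschitz on $\xi(B(x_0,r_0))$. Such outcomes can therefore exist only when $t$ lies in an interval of length $O(\varrho)$ determined by $B$. Integrating over the digits,
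$$\nu(B)\leq C\varrho\,2^{-k/(2m)}\leq C'\varrho^{1+\varepsilon},\qquad\textrm{where }\varepsilon=\frac{\log2}{2mb\log m}.$$
The mass distribution principle gives $\Hff_\sigma(\rho)\geq1+\varepsilon$.
\end{proof}

\section{Theorem \ref{A}: blow-ups, entropy and tangent lines}

We return to an arbitrary $\theta$, and write $s(\gamma)=\max_{\sigma\in\theta}e^{-\sigma(\mu(\rho\gamma))}$.

\subsection{Blow-ups of the limit set}

\begin{lemma}\label{blowup}
Assume $\gamma_n\to x$ and $\gamma_n^{-1}\to z$. After passing to a subsequence, there are $k,l\in\mathsf K$ with $ko=\xi(x)$ and $l^{-1}\check o=\check\xi(z)$, and an endomorphism $D$ of $\uu$, with the following properties.
\begin{enumerate}
\item[(i)] $D$ is a scalar on each root space, and it is the identity on $\g_{-\sigma}$ for some $\sigma\in\theta$.
\item[(ii)] Define $Y:\bord\setminus\{z\}\to\uu$ by $l\xi(y)=\exp(Y(y))o$. Then, uniformly for $y,y'$ in compact subsets of $\bord\setminus\{z\}$,
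$$\frac{\xi(\gamma_ny)-\xi(\gamma_ny')}{s(\gamma_n)}\longrightarrow k_*D\big(Y(y)-Y(y')\big).$$
\item[(iii)] The image under $Y$ of a non-empty open set lies in no affine hyperplane.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\rho(\gamma_n)=k_na_nl_n$ with $a_n=\exp\mu(\rho\gamma_n)$. We may assume $k_n\to k$ and $l_n\to l$, and these limits are as required by \eqref{cartan}. On $\g_{-\alpha}$ the map $\Ad(a_n)$ is the scalar $e^{-\alpha(\mu(\rho\gamma_n))}$. The largest of these scalars on $\uu$ is $s(\gamma_n)$, and it is attained at a root of $\theta$. So along a subsequence $\Ad(a_n)/s(\gamma_n)$ converges on $\uu$ to some $D$ satisfying (i).

On a compact subset of $\bord\setminus\{z\}$ we have, for large $n$, $l_n\xi(y)=\exp(Y_n(y))o$ with $Y_n\to Y$ uniformly. Then
$$\xi(\gamma_ny)=k_n\exp\big(\Ad(a_n)Y_n(y)\big)o,\qquad\Ad(a_n)Y_n(y)=O(s(\gamma_n)).$$
Since $s(\gamma_n)\to0$, Taylor's formula gives (ii). Item (iii) follows from Lemma \ref{dense}.
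\end{proof}

\subsection{Entropy}

The next statement is essentially contained in \cite{GMT,PSW1,PSW2}. We include the proof since it is immediate from Lemma \ref{blowup}.

\begin{prop}\label{entropy}
Let $\theta=\{\sigma\}$. Then $\Hff_\sigma(\rho)\leq h^\sigma_\rho$. If $\bord$ is a circle and $\xi$ is rectifiable, then $h^\sigma_\rho\leq1$.
\end{prop}

\begin{proof}
For $R$ large let $O_\gamma=\{y\in\bord:(y|\gamma^{-1})\leq R\}$. For each $n$, the shadows $\gamma O_\gamma$ with $|\gamma|=n$ cover $\bord$, with multiplicity bounded independently of $n$. If $\gamma_n^{-1}\to z$, the sets $O_{\gamma_n}$ eventually lie in a fixed compact subset of $\bord\setminus\{z\}$. Arguing by contradiction, Lemma \ref{blowup}(ii) gives a uniform bound $\diam\xi(\gamma O_\gamma)\leq Cs(\gamma)$. The first claim follows.

If $\bord$ is a circle, fix two disjoint arcs. For $R$ large, each $O_\gamma$ contains one of them, say $I_\gamma$. In the same way, Lemma \ref{blowup}(ii) and (iii) give $\diam\xi(\gamma I_\gamma)\geq s(\gamma)/C$. If $\xi$ is rectifiable, it follows that $\sum_{|\gamma|=n}s(\gamma)$ is bounded independently of $n$. As $s(\gamma)$ decays exponentially with $|\gamma|$, the series $\sum s(\gamma)^t$ converges for all $t>1$.
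\end{proof}

\subsection{Tangent lines}

Assume that $\bord$ is a circle and that $\xi=\xi^\theta$ is rectifiable. Parametrize the limit curve by arc length. At almost every point the parametrization has a non-zero derivative, which we call a \emph{velocity}.

\begin{prop}\label{tangent}
Let $v$ be a velocity at $\xi(x)$. Then there are $\sigma\in\theta$ with $\dim\g_\sigma=1$, and $k\in\mathsf K$ with $ko=\xi(x)$, such that $v\in k_*\g_{-\sigma}$.

Moreover, there are $z\in\bord$ and $l\in\mathsf K$ with $l^{-1}\check o=\check\xi(z)$ such that, for the same $\sigma$, the function
$$f\big(l^{-1}\exp(Y)o\big)=Y_\sigma\in\g_{-\sigma}\simeq\R$$
is monotone along $\xi(\bord\setminus\{z\})$.
\end{prop}

\begin{proof}
Let $\gamma_n\to x$ along a geodesic ray. After passing to a subsequence, $\gamma_n^{-1}\to z$ and $\gamma_n^{-1}x\to x'\neq z$, and Lemma \ref{blowup} applies. We may also assume that the $\gamma_n$ all preserve, or all reverse, the orientation.

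Let $I\subset\bord\setminus\{z\}$ be an arc containing $x'$ in its interior. The arcs $\gamma_nI$ eventually contain $x$, and they shrink to $x$. For $y\in I$, let $t_n(y)$ be the signed length of the curve from $\xi(x)$ to $\xi(\gamma_ny)$. This is a monotone function of $y$, and
$$\xi(\gamma_ny)-\xi(x)=t_n(y)v+o(|t_n(y)|).$$
Divide by $s(\gamma_n)$ and apply Lemma \ref{blowup}(ii) with $y'=\gamma_n^{-1}x$. We find that $t_n/s(\gamma_n)$ converges to a monotone function $\tau$ on $I$, and that
$$k_*D\big(Y(y)-Y(x')\big)=\tau(y)v.$$
By Lemma \ref{blowup}(iii), the image of $k_*D$ is therefore the line $\R v$. By Lemma \ref{blowup}(i), this forces $\dim\g_{-\sigma}=1$ and $D(Y)=Y_\sigma$. Hence $v\in k_*\g_{-\sigma}$, and $Y(y)_\sigma$ is monotone on $I$. As $I$ was arbitrary, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{proofA}

By \eqref{basic}, (ii) implies (i). If (i) holds, then $\rho$ is not folded by Proposition \ref{dimension}, so (iii) holds by Proposition \ref{dichotomy}. If (iii) holds, then $\xi^\sigma$ is rectifiable. Proposition \ref{entropy} and \eqref{basic} then give (ii), and Proposition \ref{tangent}, with $\theta=\{\sigma\}$, gives $\dim\g_\sigma=1$.\qed

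\section{The case of $\Theta$-positive representations}\label{positive}

In this section $\g$ is simple, $\Gamma=\pi_1S$ and $\theta=\Theta$.

\subsection{Necessary facts}

For $\sigma\in\Theta$, let $\uu_\sigma\subset\uu$ be the sum of the $\g_{-\alpha}$ such that $\alpha-\sigma$ lies in the span of $\Delta\setminus\Theta$. The group $\G$ has a \emph{$\Theta$-positive structure} if each $\uu_\sigma$ contains a closed convex cone $c_\sigma$, with non-empty interior and containing no line, that is invariant under the identity component of the Levi group $\mathsf P_\Theta\cap\check{\mathsf P}_\Theta$. We use the following facts from Guichard-Wienhard \cite{GW2}.
\begin{itemize}
\item[-] $\Theta$ is invariant under the opposition involution, so we may identify $\check\F_\Theta$ with $\F_\Theta$ and $\check\xi$ with $\xi$.
\item[-] Each $\sigma\in\Theta$ has multiplicity one, and $c_\sigma$ is unique up to sign.
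\item[-] Given a choice $c=(c_\sigma)$ of cones, let $U^{\geq0}_c$ be the closed semigroup generated by the sets $\exp(c_\sigma)$. The \emph{positive semigroup} $U_c^{>0}$ consists of those $u\in U_c^{\geq0}$ such that $uo$ is transverse to $o$.
\end{itemize}

Given $z\in\bord$, choose $g\in\G$ with $g\check o=\xi(z)$, and write
\begin{equation}\label{u}\xi(x)=g\,u(x)\,o\qquad\textrm{with }u(x)\in\exp\uu,\ x\neq z.\end{equation}
The orientation of $S$ orders $\bord\setminus\{z\}$. The $\Theta$-Anosov representation $\rho$ is \emph{$\Theta$-positive} if for every $z$ there is a choice $c$ such that $u(x)^{-1}u(y)\in U_c^{>0}$ whenever $x<y$. This says that $\xi$ is a positive map in the sense of \cite{GW2,GLW}.

For $H$ in the open Weyl chamber, the maps $e^{t\sigma(H)}\Ad(\exp tH)$ preserve $c_\sigma$. As $t\to\infty$ they converge on $\uu_\sigma$ to the projection $Y\mapsto Y_\sigma$. The image of $c_\sigma$ under this projection is thus a half-line contained in $c_\sigma$. Hence
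\begin{equation}\label{sign}
\g_{-\sigma}\subset c_\sigma\cup-c_\sigma,\qquad\textrm{and }Y\mapsto Y_\sigma\textrm{ does not change sign on }c_\sigma.
\end{equation}

The subspace $\uu_\sigma\subset\mathsf T_o\F_\Theta$ is invariant under $\mathsf P_\Theta$, which acts on it through the Levi group. So $c_\sigma\cup-c_\sigma$ extends to a $\G$-invariant field of double cones $\mathcal C_\sigma\subset\mathsf T\F_\Theta$. Over an arc there are exactly two continuous ways to select a \emph{half} of $\mathcal C_\sigma$. On the set of flags $guo$, with $g$ fixed and $u\in\exp\uu$, the cones $(gu)_*c_\sigma$ form such a half.

\subsection{Velocities have a sign}

Assume $\xi$ is rectifiable, and parametrize it compatibly with the orientation. By Proposition \ref{tangent} and \eqref{sign}, every velocity belongs to $\mathcal C_\sigma$ for some $\sigma\in\Theta$. This root is unique, and we call it the \emph{type} of the velocity.

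\begin{lemma}\label{half}
Let $I\subset\bord$ be an arc and let $\sigma\in\Theta$. All velocities of type $\sigma$ along $\xi(I)$ lie in the same half of $\mathcal C_\sigma$.
\end{lemma}

\begin{proof}
We may assume that some velocity has type $\sigma$. Proposition \ref{tangent} then provides $z$, $l$ and $f$. The statement is $\Gamma$-invariant and the orbit of $z$ is dense, so we may assume $z\notin I$. Let $O\supset I$ be an open arc whose closure avoids $z$.

Changing the sign of $f$ if necessary, $f\circ\xi$ is non-decreasing on $O$. Since $\exp(Y)\mapsto Y_\sigma$ is a morphism, \eqref{sign} shows that $\mathrm df\geq0$ on one half $\mathcal C^+$ of $\mathcal C_\sigma$ over $\xi(O)$.

Each $\gamma\in\Gamma_O$ sends $\mathcal C^+$ into $\mathcal C^+$ or into $-\mathcal C^+$. This defines a morphism $\Gamma_O\to\{\pm1\}$, whose kernel $\Gamma^+$ has Zariski-dense image by Lemma \ref{dense}.

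Let $v\in k_*\g_{-\sigma}$ be a velocity of type $\sigma$ along $\xi(I)$. The rational function $g\mapsto\mathrm df(g_*v)$ on $\G$ is non-zero at $g=l^{-1}k^{-1}$. So it is non-zero at $\rho(\gamma)$ for some $\gamma\in\Gamma^+$. As $\gamma$ preserves the orientation, $f\circ\rho(\gamma)\circ\xi=f\circ\xi\circ\gamma$ is non-decreasing on $O$. Hence $\mathrm df(\rho(\gamma)_*v)>0$. It follows that $\rho(\gamma)_*v\in\mathcal C^+$, and therefore $v\in\mathcal C^+$.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

If $\Hff_\Theta(\rho)=1$, then $\Hff_\sigma(\rho)=1$ for all $\sigma\in\Theta$, because the projections $\F_\Theta\to\F_\sigma$ are Lipschitz. If every $\xi^\sigma$ is rectifiable, then so is $\xi^\Theta$, because $\F_\Theta$ embeds in the product of the $\F_\sigma$. By Theorem \ref{A}, conditions (ii) and (iii) are thus both equivalent to the rectifiability of $\xi=\xi^\Theta$.

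Assume $\xi$ is rectifiable. Fix $z$ and write $\xi$ as in \eqref{u}. As a function of the arc length $t$, the curve $u$ is locally Lipschitz. By Lemma \ref{half} there is a choice $c$ of cones such that
$$u^{-1}\dot u\in\bigcup_{\sigma\in\Theta}c_\sigma\qquad\textrm{for almost every }t.$$
On a compact interval, approximate $u^{-1}\dot u$ in $L^1$ by step functions with values in this union. The solutions of the corresponding differential equations are products of elements of the sets $\exp(c_\sigma)$, and they converge. Hence $u(x)^{-1}u(y)\in U^{\geq0}_c$ for $x<y$. Since $\xi(x)$ and $\xi(y)$ are transverse, this element lies in $U_c^{>0}$. So $\rho$ is $\Theta$-positive.

Conversely, assume $\rho$ is $\Theta$-positive, and let $\sigma\in\Theta$. By \eqref{sign}, the morphism $u\mapsto(\log u)_\sigma$ does not change sign on $U^{\geq0}_c$. So $x\mapsto(\log u(x))_\sigma$ is monotone. This morphism is trivial on $\exp(\uu)\cap\mathsf P_\sigma$, so it descends to a non-constant regular function on the open cell of $\F_\sigma$. By Lemma \ref{monotone}, $\xi^\sigma$ is rectifiable. As this holds for all $\sigma\in\Theta$, so is $\xi$.\qed

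\begin{cor}\label{borel}
Let $\g$ be simple and let $\rho:\pi_1S\to\G$ be $\Delta$-Anosov with Zariski-dense image. Then $\Hff_\Delta(\rho)=1$ if and only if $\g$ is split and $\rho$ is Hitchin.
\end{cor}

\begin{proof}
If $\Hff_\Delta(\rho)=1$, then all simple roots have multiplicity one by Theorem \ref{A}. The Lie algebra of the centralizer of $\mathfrak a$ in $\mathsf K$ then acts trivially on each line $\g_{\pm\sigma}$. These lines generate $\g$, so that Lie algebra vanishes and $\g$ is split. A split group has a $\Delta$-positive structure, and its $\Delta$-positive representations are the Hitchin representations (Fock-Goncharov \cite{FG}). Both implications now follow from Theorem \ref{B}.
\end{proof}

\section{The case of complex groups}

Let $\rho:\pi_1S\to\PGL(d,\C)$, with $d\geq2$, be irreducible and projective Anosov. Let $\mathsf H$ be the identity component of its Zariski closure, where $\PGL(d,\C)$ is regarded as a \emph{real}-algebraic group, and let $\h$ be its Lie algebra.

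The group $\mathsf H$ acts irreducibly on $\C^d$. Indeed, by Clifford's theorem $\C^d$ is a sum of $\mathsf H$-isotypic components, which $\pi_1S$ permutes transitively. The attracting lines of the elements of $\rho(\pi_1S)\cap\mathsf H$ lie in the union of these components, and they are dense in the limit curve. This curve is connected and invariant, so there is only one component. It has multiplicity one because $\mathsf H$ contains proximal elements.

It follows that $\mathsf H$ is semi-simple, and that the space of highest restricted weight $\chi$ is a complex line $\C v$. Let $\theta\neq\emptyset$ be the set of simple restricted roots of $\h$ that are not orthogonal to $\chi$. The stabilizer of $\C v$ in $\mathsf H$ is $\mathsf P_\theta$. The finite index subgroup $\rho^{-1}(\mathsf H)$ is $\theta$-Anosov in $\mathsf H$, and the limit curve of $\rho$ is the image of $\xi^\theta$ under the embedding $\F_\theta\to\PP(\C^d)$ (see \cite{GW1,GGKW}). Theorem \ref{A} now gives:
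\begin{equation}\label{mult}
\textrm{if the limit curve has dimension $1$, then $\dim\h_\sigma=1$ for all }\sigma\in\theta.
\end{equation}

\begin{cor}\label{bowen}
If the limit curve of $\rho$ in $\PP(\C^d)$ has Hausdorff dimension $1$, then $\rho$ is conjugate into $\PGL(d,\R)$.
\end{cor}

\begin{proof}
The centralizer $\h_0$ of $\mathfrak a$ acts on $\C v$ by a character $\lambda:\h_0\to\C$. We claim that $\lambda$ is real.

Since $\h=[\h,\h]$, the space $\h_0$ is spanned by $[\h_0,\h_0]$ and the spaces $[\h_\alpha,\h_{-\alpha}]$ for positive $\alpha$. The positive root spaces are generated by the simple ones, so by the Jacobi identity it suffices to take $\alpha=\sigma$ simple. Now $\lambda$ vanishes on $[\h_0,\h_0]$. If $\sigma\notin\theta$, then both $\h_\sigma$ and $\h_{-\sigma}$ annihilate $v$, so $\lambda$ vanishes on their bracket. If $\sigma\in\theta$, then by \eqref{mult} the bracket is a line of $\mathfrak a$, on which $\lambda=\chi$ is real. This proves the claim.

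The real $\h$-module $W$ generated by $v$ therefore has $\chi$-weight space $\R v$. The complex submodule $W\cap iW$ does not contain $v$, so it is zero, and $\C^d=W\oplus iW$. By Schur's lemma, an $\h$-invariant real form of $\C^d$ is unique up to a scalar. Since $\rho(\pi_1S)$ normalizes $\h$, it preserves $\PP(W)$.
\end{proof}

\begin{cor}\label{complex}
Let $\mathbf G$ be a complex simple adjoint group, and let $\rho:\pi_1S\to\mathbf G$ be $\{\sigma\}$-Anosov and Zariski-dense over $\C$. If $\Hff_\sigma(\rho)=1$, then $\rho$ takes values in a real form of $\mathbf G$. If $\rho$ is $\Delta$-Anosov, then $\Hff_\Delta(\rho)=1$ if and only if $\rho$ is a Hitchin representation into a split real form.
\end{cor}

\begin{proof}
Apply the above discussion to the composition of $\rho$ with the fundamental representation of $\sigma$. Let $\g$ be the Lie algebra of $\mathbf G$. Zariski-density gives $\h+i\h=\g$, so $\h\cap i\h$ is an ideal, and $\h$ is either $\g$ or a real form of $\g$. All restricted roots of $\g$, viewed as a real Lie algebra, have multiplicity $2$. So \eqref{mult} excludes $\h=\g$, and $\rho$ takes values in the normalizer of the real form $\h$.

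If $\rho$ is $\Delta$-Anosov and takes values in a real form, then it is Anosov for all the simple restricted roots of that form, and its limit curve lies in the full flag manifold of that form. The second statement thus follows from the first and Corollary \ref{borel}.
\end{proof}

\begin{cor}\label{grass}
Let $\rho:\pi_1S\to\PGL(d,\C)$ be $\{\sigma_k\}$-Anosov and Zariski-dense over $\C$. If $\Hff_{\sigma_k}(\rho)=1$, then either $\rho$ is conjugate into $\PGL(d,\R)$, or $d=2k$ and $\rho$ is conjugate to a maximal representation in $\mathsf{PU}(k,k)$.
\end{cor}

\begin{proof}
By Corollary \ref{complex}, $\h$ is a real form of $\mathfrak{sl}(d,\C)$. By \eqref{mult}, applied in $\Lambda^k\C^d$, the roots in $\theta$ have multiplicity one. Apart from $\mathfrak{sl}(d,\R)$, the only real form with a simple restricted root of multiplicity one is $\mathfrak{su}(n,n)$ with $d=2n$, and that root is the long one (Knapp \cite[Appendix C]{Knapp}).

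In this case $\mathsf P_\theta$ is the stabilizer of an isotropic $n$-plane, and it preserves no other proper non-zero subspace. It also preserves a $k$-plane, so $k=n$. The set $\theta$ defines the positive structure whose positive representations are the maximal ones \cite{GW2,GLW}, and Theorem \ref{B} concludes.
\end{proof}

\end{document}
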